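\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Ocal}{\mathcal O}
\newcommand{\Jcal}{\mathcal J}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\B}{\mathrm B}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\iHom}{\mathcal{H}om}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
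\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}

\title[Dualizability and compact generation]{Dualizability and compact generation for quasi-compact quasi-separated algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which quasi-compact quasi-separated algebraic stacks, classical or spectral, have a dualizable $\infty$-category of quasi-coherent sheaves. Nothing further is assumed about the base, the stabilizers or the diagonal. There are exactly three obstructions, one of which occurs only for non-Noetherian stacks with infinitely many residue characteristics. For classical stacks we also show that dualizability is equivalent to compact generation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a quasi-compact quasi-separated (qcqs) scheme $X$, the stable $\infty$-category $\QCoh(X)$ is compactly generated. For algebraic stacks this can fail: Hall, Neeman and Rydh \cite{HNR} showed that a copy of $\GG_a$ in a stabilizer of positive characteristic rules it out. Stefanich \cite{St} proved that such a subgroup rules out even the weaker property of dualizability. His main theorem says that nothing else obstructs dualizability, provided that $X$ is Noetherian, has affine stabilizers, and has separated diagonal. He expects the first and third hypotheses to be unnecessary.

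The goal of this paper is to remove all three hypotheses. Affineness of the stabilizers can simply be deleted. Each of the other two conceals a further obstruction.

\begin{definition}\label{def conditions}
Let $X$ be a classical qcqs algebraic stack.
\begin{enumerate}[\indent(a)]
\item $X$ is \emph{well stabilized} \cite{HNR, St} if no stabilizer at a geometric point of positive characteristic contains $\GG_a$. Equivalently, the reduced identity components of these stabilizers are semi-abelian.
\item $X$ is \emph{tamely separated} if, for every valuation ring $V$ of characteristic $p>0$ and every $x \in X(V)$, an automorphism $g$ of $x$ with $g^p=1$ is trivial as soon as it is trivial over the fraction field.
\item $X$ is \emph{eventually concentrated} if, for every qcqs algebraic stack $Y$ with affine stabilizers and every representable map $Y \to X$, the stack $Y[1/N]$ has finite cohomological dimension for some integer $N\geq 1$.
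\end{enumerate}
\end{definition}

Condition (b) holds if the diagonal is separated. If $X$ has affine stabilizers, (c) just says that some $X[1/N]$ has finite cohomological dimension. In general it is enough to test (c) on a single $Y$, the cover constructed in section \ref{section covers}.

\begin{theorem}\label{theorem main}
Let $X$ be a qcqs spectral algebraic stack, with classical truncation $X_\cl$. The following are equivalent:
\begin{enumerate}[\normalfont\indent(1)]
\item $\QCoh(X)$ is dualizable.
\item Products in $\QCoh(X)$ have bounded cohomological amplitude.
\item $\QCoh(X_\cl)$ is compactly generated.
\item $X_\cl$ is well stabilized, tamely separated and eventually concentrated.
\end{enumerate}
If $X$ has $0$-affine diagonal, these are also equivalent to the $1$-affineness of $X$.
\end{theorem}

In most cases of interest condition (c) can be omitted:

\begin{corollary}\label{corollary main}
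Let $X$ be a classical qcqs algebraic stack which has finitely presented inertia (for instance, is Noetherian) or has finitely many residue characteristics. Then $\QCoh(X)$ is dualizable, or equivalently compactly generated, if and only if $X$ is well stabilized and tamely separated.
\end{corollary}

Thus the categorical conditions in \cite[theorem 1.0.7]{St} stay equivalent to each other without Noetherianity and separatedness. The next example shows that they do not stay equivalent to well stabilization.

\begin{example}
(i) Let $G$ be the quotient of the constant group $\ZZ/p$ over $\mathbb A^1_{\FF_p}$ by the open subgroup which is trivial at the origin and everything elsewhere. Then $\B G$ is a smooth Deligne--Mumford stack of finite type satisfying (a) and (c), but not (b).

(ii) Let $A \subseteq \prod_p \FF_p[t^p-t]$ be the ring of sequences $(a_p)$ for which there is $r \in \QQ$ with $a_p = r \bmod p$ for almost all $p$. Let $\GG_a$ act by translating $t$, and put $X = [\Spec(A)/\GG_a]$. Then $X_{\FF_p} = \B(\ZZ/p)_{\FF_p}$ and $X_\QQ = \B\GG_{a,\QQ}$. So $X$ has affine diagonal and satisfies (a) and (b), but not (c). Here $\QCoh(X)$ is not dualizable, although $\QCoh(X \otimes \ZZ_{(p)})$ is dualizable for every $p$. In particular, no condition imposed separately on each field or valuation ring mapping to $X$ can replace (c).
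\end{example}

Let us mention the closest earlier results besides \cite{St}. Drinfeld and Gaitsgory \cite{DG} proved dualizability for stacks of finite type with affine stabilizers in characteristic zero. Hall \cite{Ha} bounded products using descendability, assuming finite cohomological dimension. Compact generation was proved by Hall and Rydh for quasi-finite separated diagonal \cite{HR2} and for well stabilized classifying stacks over a field \cite{HR1}. The case of affine diagonal with closed points of positive characteristic is treated in \cite[theorem 1.12]{AHHR}.

The proof has three main steps. First, we show that dualizability amounts to a weak form of Mathew's descendability \cite{Ma}, and so descends along proper and Nisnevich covers. Second, we use compactified Jacobians to build such covers with affine stabilizers. Third, we study the formal neighborhood of a stratum. This gives an excision theorem for tamely separated stacks, and compact objects supported on the stratum. The latter is the step identified in \cite{St} as missing from a proof of compact generation by Efimov's theorem on extensions, and we then follow the strategy proposed there.

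We leave two questions open. We do not prove compact generation for stacks which are not classical. Also, for affine stabilizers, (c) forces the stabilizers in almost all positive characteristics to be linearly reductive, and we do not know whether the converse holds.

\subsection{Conventions and notation}

Category means $\infty$-category, and t-structures are indexed homologically. A \emph{stack} is a classical qcqs algebraic stack. A \emph{spectral stack} is a qcqs spectral algebraic stack in the sense of \cite{St}, where $0$- and $1$-affineness are also defined. The t-structure on $\QCoh(X)$ is left and right complete. We write $\QCoh_Z(X)$ for the objects supported on a closed subset $Z$, and $X_{(p)} = X\otimes \ZZ_{(p)}$. An affine cover is a faithfully flat (almost) finitely presented map from an affine scheme.

Representable means representable by algebraic spaces. A morphism is \emph{concentrated} if its base changes to affine schemes have finite cohomological dimension. Its pushforward then has bounded amplitude, preserves colimits, and satisfies flat base change and the projection formula \cite{HR2}. Representable morphisms are concentrated, and satisfy base change for all spectral fiber products \cite{SAG}.

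We use the following results repeatedly.
\begin{enumerate}[\indent(A)]
\item \cite{Ry} Every stack is a cofiltered limit, along affine maps, of stacks of finite type over $\ZZ$.
\item \cite[theorem 2.1]{HR1} A stack with affine stabilizers has finite cohomological dimension if it lies over $\QQ$, or has nice stabilizers, or has finitely presented inertia and nice stabilizers in positive characteristic. A group is nice if its identity component is of multiplicative type and its number of components is invertible.
\item \cite[section 1]{Ef} A presentable stable category $\mathcal C$ is dualizable if and only if $\colim\colon \operatorname{Ind}(\mathcal C) \to \mathcal C$ has a left adjoint, if and only if products distribute over filtered colimits.
\item \cite[proposition 3.3; 6.3 in some versions]{Ef} Let $\mathcal A \to \mathcal C \to \mathcal B$ be a short exact sequence of presentable stable categories whose functors have colimit preserving right adjoints. If $\mathcal A$ and $\mathcal B$ are compactly generated and $\mathcal C$ is dualizable, then $\mathcal C$ is compactly generated.
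\end{enumerate}

\section{Bounded products and descent}

We say that a spectral stack $X$ has \emph{bounded products} if, for some $d$, every product of connective objects of $\QCoh(X)$ is $(-d)$-connective. In \ref{subsection descent} we show that this property descends along many covers, and in \ref{subsection criterion} we identify it with dualizability.

\subsection{Weakly descendable morphisms}\label{subsection descent}

\begin{lemma}\label{lemma heart}
A limit preserving functor $\Phi$ between presentable stable categories with left complete t-structures which sends the heart to $(-d)$-connective objects does the same to all connective objects. In particular, a spectral stack $X$ has bounded products if and only if $X_\cl$ does.
\end{lemma}
\begin{proof}
For connective $F$ we have $\Phi(F) = \lim \Phi(\tau_{\leq m}F)$. The terms are $(-d)$-connective and the $m$-th fiber is $(m-d)$-connective. So each truncation of the tower is eventually constant, and by left completeness its value is the truncation of the limit. For the last claim, pushforward from $X_\cl$ is t-exact and conservative, preserves products, and identifies the hearts.
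\end{proof}

Call a map $a\colon A \to \Ocal_X$ in $\QCoh(X)$ a \emph{surjection} if it is surjective on $H_0$. It then splits on an affine cover, so $A \otimes F \to F$ is surjective on homology for every $F$.

\begin{definition}
For a concentrated morphism $f\colon Y \to X$, let $\xi_f\colon J_f \to \Ocal_X$ be the fiber of $\Ocal_X \to f_*\Ocal_Y$. We say that $f$ is \emph{weakly descendable} if $a \otimes \xi_f^{\otimes n} = 0$ for some surjection $a$ and some $n$.
\end{definition}

The case $a = \mathrm{id}$ is descendability in the sense of \cite{Ma}.

\begin{proposition}\label{prop descent}
If $f\colon Y \to X$ is weakly descendable and $Y$ has bounded products, then so does $X$.
\end{proposition}
\begin{proof}
Let $F_\alpha$ be connective, and choose $a$ and $n$ as above. The map $\prod (J_f^{\otimes n} \otimes F_\alpha) \to \prod F_\alpha$ becomes null after precomposition with $a \otimes \mathrm{id}$, so it vanishes on homology. Hence the homology of $\prod F_\alpha$ embeds in that of the cofiber. The cofiber is an iterated extension of the objects $f_* \prod f^*(J_f^{\otimes i} \otimes F_\alpha)$ with $i<n$. These are bounded below independently of the family.
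\end{proof}

\begin{proposition}\label{prop examples}
The following morphisms are weakly descendable:
\begin{enumerate}[\normalfont\indent(1)]
\item a proper representable surjection $f$ onto a Noetherian stack;
\item $(X \setminus Z) \amalg Y \to X$, where $Z$ is a finitely presented closed substack and $f\colon Y \to X$ is flat, concentrated, and an isomorphism over $Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Proper surjections of Noetherian schemes are descendable \cite[proposition 11.25]{BS}. By Chow's lemma, some $\xi_f^{\otimes n}$ therefore vanishes on an affine cover of $X$. As $J_f$ is coherent, $\iHom(J_f^{\otimes n}, \Ocal_X)$ commutes with flat pullback. So the map $\Ocal_X \to \iHom(J_f^{\otimes n}, \Ocal_X)$ is zero on $H_0$, and we take $a$ to be its fiber.

(2) Let $j$ be the inclusion of $X \setminus Z$. Flatness gives $J_f \otimes \Ocal_Z = 0$. Locally $J_j$ is a colimit of shifted Koszul complexes, which are finite extensions of $\Ocal_Z$-modules. Thus $J_f \otimes J_j=0$, and $\xi_{j \amalg f}^{\otimes 2}$ factors through this object.
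\end{proof}

Call a representable morphism of stacks $Y \to X$ a \emph{descent cover} if every stack $X'$ over $X$ has bounded products whenever the classical fiber product $Y \times_X X'$ does. Descent covers are stable under composition and base change. By a Nisnevich cover we mean a representable \'etale morphism with sections over the strata of a finite stratification.

\begin{corollary}\label{cor covers}
Proper representable surjections onto Noetherian stacks, and Nisnevich covers of Noetherian stacks, are descent covers.
\end{corollary}
\begin{proof}
Weak descendability of a representable morphism is stable under spectral base change. So the proper case follows from the three preceding results.

Quasi-compact open substacks inherit bounded products, since $\prod F_\alpha = j^*\prod j_*F_\alpha$. Given a Nisnevich cover $Y$, choose opens $\emptyset = X^0 \subseteq \dots \subseteq X^m = X$ with sections over the reduced strata $X^i \setminus X^{i-1}$. Remove from $Y \times_X X^i$ the points over this stratum which are not on the section. The result is an open substack of $Y$ which is an isomorphism over the stratum. Now pull back to $X'$ and induct on $i$, using proposition \ref{prop examples}(2).
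\end{proof}

\subsection{A criterion for dualizability}\label{subsection criterion}

\begin{theorem}\label{theorem criterion}
For a spectral stack $X$ the following are equivalent:
\begin{enumerate}[\normalfont\indent(1)]
\item $\QCoh(X)$ is dualizable.
\item There are a surjection $a\colon A \to \Ocal_X$ and $n \geq 1$ such that $u \circ a = 0$ for every map $u$ from $\Ocal_X$ to an $n$-connective object.
\item $X$ has bounded products.
\end{enumerate}
They imply that affine covers of $X_\cl$ are weakly descendable. If $X$ has $0$-affine diagonal, they are equivalent to $1$-affineness.
\end{theorem}

\begin{corollary}\label{cor ascent}
A stack of finite cohomological dimension has bounded products. If $Y \to X$ is a representable morphism of stacks and $X$ has bounded products, then so does $Y$.
\end{corollary}
\begin{proof}
In the first case (2) holds with $a=\mathrm{id}$, by lemma \ref{lemma heart}. In the second, an affine cover $U \to X$ pulls back to a weakly descendable map $U \times_X Y \to Y$. Its source is a qcqs algebraic space, so it has finite cohomological dimension.
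\end{proof}

The proof of the theorem needs one lemma.

\begin{lemma}\label{lemma tower}
Let $q\colon U \to X$ be an affine cover of a stack and let $n\geq 1$. Then $J_q^{\otimes n}$ is the colimit of a sequence $M_i$ such that the tower $H_k(\iHom(M_i, F))$ is pro-zero for all $k<n$ and all $F \in \QCoh(X)^\heartsuit$.
\end{lemma}
\begin{proof}
We will find pseudo-coherent $M_i$ such that, for each $i$, some $q^*M_i \to q^*M_j$ factors through a perfect complex $P$ of Tor-amplitude $\leq -n$. This suffices, because $\iHom(M_i,F)$ commutes with flat pullback and $P^\vee \otimes q^*F$ is $n$-connective. The property is stable under pullback, so by (A) we may assume that $X$ has finite type over $\ZZ$.

By base change, $q^*J_q$ is the fiber of $\Ocal(U) \to \Gamma(U\times_X U, \Ocal)$. Since $U \times_X U \to U$ is faithfully flat, this fiber has Tor-amplitude in $[-c,-1]$ for some $c$. So $M=J_q^{\otimes n}$ has Tor-amplitude in $[-cn,-n]$. The category $\QCoh(X)_{[-cn,-n]}$ is compactly generated by coherent complexes \cite[proof of corollary 5.2.4]{St}, and $M$ has countably generated homology. Hence $M$ is the colimit of a sequence of such complexes $M_i$.

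On the other hand, by Lazard's theorem $q^*M$ is a filtered colimit of perfect complexes of Tor-amplitude in $[-cn,-n]$. The map $q^*M_i \to q^*M$ factors through one of these, and then through some $q^*M_j$. After increasing $j$ the composite is the transition map.
\end{proof}

\begin{proof}[Proof of theorem \ref{theorem criterion}]
Assume (1). Apply the left adjoint in (C) to $\Ocal_X$. This writes $\Ocal_X$ as a filtered colimit of objects $A_i$ such that every composite $A_i \to \Ocal_X \to \bigoplus G_m$ factors through a finite sum. By quasi-compactness one of the maps $A_i \to \Ocal_X$ is a surjection $a$. If (2) fails, choose $u_n\colon \Ocal_X \to G_n$ with $G_n$ $n$-connective and $u_na \neq 0$, for every $n$. Left completeness gives $\prod G_n = \bigoplus G_n$, a contradiction.

Assume (2). It passes to $X_\cl$ by adjunction, so to prove (3) we may assume that $X$ is classical. Let $q$ be an affine cover and put $D_i = \iHom(M_i, \Ocal_X)$, with $M_i$ as in lemma \ref{lemma tower}. The map $\xi_q^{\otimes n}$ gives compatible maps $\Ocal_X \to \tau_{\geq 0} D_i$. The tower $\tau_{[0,n-1]}D_i$ is pro-zero, so each of these factors through $\tau_{\geq n}D_i$ and is killed by $a$. Thus $v = a \otimes \xi_q^{\otimes n}$ vanishes on every $N_i = A \otimes M_i$.

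We now use the standard squaring argument for phantom maps (compare \cite[lemma 11.22]{BS}). Writing $\hom$ for mapping spectra, $v$ lifts to $\pi_0 \lim \tau_{\geq 1}\hom(N_i, \Ocal_X)$. So $v \otimes v$ lifts to $\pi_0 \lim \tau_{\geq 2} \hom(N_i \otimes N_i, \Ocal_X)$, which is zero. Hence $q$ is weakly descendable, and (3) follows from proposition \ref{prop descent}.

Assume (3), with bound $d$. As in \cite[corollary 5.2.4]{St} we check distributivity. For a family $F = (F_{\alpha, \beta})$ of filtered diagrams, let $\Phi(F)$ be the cofiber of
\[
\colim_{(\beta_\alpha)} \prod_\alpha F_{\alpha, \beta_\alpha} \longrightarrow \prod_\alpha \colim_\beta F_{\alpha,\beta}.
\]
The functor $\Phi$ is exact. It sends $m$-connective families to $(m-d)$-connective objects, and $m$-truncated families to $(m+1)$-truncated objects. Let $q_k\colon U_k \to X$ be the \v Cech nerve of an affine cover. The category $\QCoh(U_k)$ is compactly generated \cite[proposition 9.6.1.1]{SAG} and $q_{k*}$ preserves limits and colimits, so $\Phi(q_{k*}q_k^*F)=0$. If $F$ is $m$-truncated, the fiber of $F \to \Tot_k q_{\bullet *}q_\bullet^*F$ is $(m-k)$-truncated for every $k$, and therefore $\Phi(F)=0$. In general $\Phi(F) = \Phi(\tau_{>m}F)$ for all $m$, so again $\Phi(F)=0$. This proves (1).

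Finally, $1$-affineness implies (1) by \cite[proposition 3.1.5]{St}. Conversely, suppose that the diagonal is $0$-affine. By \cite[proposition 3.3.12]{St}, $X$ is $1$-affine if every connective $F$ is the realization of $\iHom(q_{\bullet *}\Ocal, F)$. The cofiber of the map from the $(n-1)$-skeleton to $F$ is $\iHom(J_q^{\otimes n}, F)$. So it suffices to show that this object is $(n-d-1)$-connective. By lemma \ref{lemma heart} we may take $F$ in the heart, and then $X$ classical. The object is then the limit of the tower $\iHom(M_i,F)$. By lemma \ref{lemma tower}, the limit of the truncations $\tau_{<n}$ of this tower agrees with that of the truncations $\tau_{<-k}$ for every $k \geq 0$, so it is zero. The limit of the truncations $\tau_{\geq n}$ is $(n-d-1)$-connective by (3).
\end{proof}

\section{Well stabilized and tamely separated stacks}

Conditions (a) and (b) pass to stacks which are representable over $X$. In this section we show that they survive Noetherian approximation one prime at a time, and that both are necessary for dualizability.

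\subsection{Approximation}

\begin{lemma}\label{lemma constructible}
Let $G$ be a finitely presented group algebraic space over an affine scheme $S$. The locus where the geometric fiber contains $\GG_a$ is constructible. There is $N \geq 1$ such that every other geometric fiber has a semi-abelian subgroup with finite quotient of degree dividing $N$.
\end{lemma}
\begin{proof}
We may assume that $S$ has finite type over $\ZZ$. By Noetherian induction it suffices to treat a dense open subset of an integral $S$. After a finite extension, the generic fiber contains either $\GG_a$ or a semi-abelian subgroup with finite quotient \cite[lemma 4.1]{HNR}. Either subgroup spreads out over a finite flat cover of a dense open subset, and the two cases exclude each other in every fiber.
\end{proof}

\begin{proposition}\label{prop approximation}
A well stabilized, tamely separated stack $X$ over $\ZZ_{(p)}$ admits an affine morphism to a well stabilized, tamely separated stack of finite type over $\ZZ_{(p)}$.
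\end{proposition}
\begin{proof}
By (A), write $X = \lim X_\lambda$ over $\ZZ_{(p)}$, with an initial index $0$. Let $U = \lim U_\lambda$ be compatible smooth affine covers of the fibers over $\FF_p$. The loci in $U_\lambda$ where the stabilizer contains $\GG_a$ form an inverse system of constructible sets. The stabilizer at a geometric point of $X$ is the intersection of the stabilizers at its images, so it equals one of them. Hence this system has empty limit. By compactness of the constructible topology it is eventually empty.

Let $P_U$ be the closed subspace $\{g : g^p=1\}$ of the inertia group over $U$. Points with values in valuation rings lift to $U$ after a faithfully flat extension. So, by the valuative criterion, tame separatedness says that the identity section $U \to P_U$ is proper, that is, a closed immersion. Since $X \to X_0$ is affine, $P_U$ is closed in $P_{U_0} \times_{U_0} U$. Thus the identity section of $P_{U_0}$ becomes a closed immersion over $U$, and hence over $U_\lambda$ for all large $\lambda$. For these $\lambda$, the map $U_\lambda \to P_{U_\lambda}$ is a closed immersion.
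\end{proof}

\subsection{Non dualizability}

\begin{proposition}\label{prop necessity}
A stack $X$ with bounded products is well stabilized and tamely separated.
\end{proposition}
\begin{proof}
In positive characteristic $\QCoh(\B\GG_{a,k})$ is not dualizable \cite[theorem 5.2.1]{St}. So the first claim follows from corollary \ref{cor ascent} and theorem \ref{theorem criterion}.

Suppose that $(V,x,g)$ violates condition (b). We first reduce to rank one. The equalizer $E$ of $g$ and $1$ maps to $\Spec(V)$ by a finite type monomorphism, so it is a scheme. The closure in $E$ of the generic point is flat, hence finitely presented \cite[I.3.4.7]{RG}. It is therefore an open subscheme $\Spec(V[1/t])$, with $t$ a nonzero nonunit. Let $\mathfrak q$ be the smallest prime containing $t$, and $\mathfrak p$ the largest prime not containing $t$. Then $g$ is trivial over $V_{\mathfrak p}$, but not over
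\[
V_{\mathfrak q} = V_{\mathfrak p} \times_{\kappa(\mathfrak p)} V_{\mathfrak q}/\mathfrak p.
\]
Sections of $E$ over the two factors would land in one affine open and glue. So $g$ is nontrivial over $V_{\mathfrak q}/\mathfrak p$. We may thus assume that $V$ is complete of rank one, with fraction field $K = V[1/t]$.

Let $G \subseteq \Aut(x)$ be the closure of the generic identity. It is a flat, finitely presented, quasi-finite group with $G_K=1$, and $g \in G(V)$. By corollary \ref{cor ascent}, the stack $\B G$ satisfies condition (2) of theorem \ref{theorem criterion} for some $a$ and $n$. The induced surjection $\tau_{[0,n]}A \to \Ocal$ still kills $H^n(\B G, F)$ for all $F$ in the heart. It splits over $\B G_K = \Spec(K)$, and cohomology of truncated objects commutes with inverting $t$. So some power $t^N\colon \Ocal \to \Ocal$ factors through it. Hence $t^N$ kills all the groups $H^n(\B G, F)$.

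The groups $G \otimes V/t^m$ are finite and free, so they are the reductions of a finite free group scheme $H$ over $V$. The element $g$ gives $h \in H(V)$ with $h^p=1$. We have $h \neq 1$, since sections of $E$ over all the rings $V/t^m$ would give a section over $V$. Thus $H_K$ contains $\ZZ/p$. By Shapiro's lemma, the representation of $H_K$ induced from the trivial representation of $\ZZ/p$ has nonzero $H^n$. Let $M$ be an $H$-stable lattice in it. Then $H^n(\B H, M)$ is a finitely presented $V$-module of positive rank, so it has $V$ as a summand. Its reduction modulo $t^m$ embeds in $H^n(\B H, M/t^m) = H^n(\B G, M/t^m)$. For $m>N$ this is a contradiction.
\end{proof}

\section{Covers with affine stabilizers}\label{section covers}

The goal of this section is the following result, which needs no hypothesis on the stabilizers.

\begin{theorem}\label{theorem cover}
Every stack of finite type over a localization of $\ZZ$ has a descent cover of finite type by a stack with affine stabilizers.
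\end{theorem}

The abelian part of the generic stabilizer defines a torsor under a Jacobian. We will extend a multiple of this torsor over the whole stack and compactify it.

\subsection{Specialization and extension}

We begin by showing that only the generic stabilizer needs to be made affine.

\begin{lemma}\label{lemma specialization}
If the generic stabilizer of an integral Noetherian stack $X$ is affine, then all its stabilizers are affine.
\end{lemma}
\begin{proof}
Realize a specialization of the generic point by a map $x\colon \Spec(V) \to X$, where $V$ is a complete discrete valuation ring with uniformizer $t$ and algebraically closed residue field $k$. Let $G = \Aut(x)$, and let $G_{\mathrm{ant}}$ be the kernel of the affinization of $G_k$. This subgroup is smooth, connected and commutative, and it acts trivially on all representations of $G_k$.

We claim that every $\gamma \in G_{\mathrm{ant}}(k)$ of finite order $e$ invertible in $k$ lifts to $G(V)$. Suppose that $\gamma_m \in G(V/t^m)$ is a lift with $\gamma_m^e=1$. The extensions of $x|_{V/t^m}$ to $V/t^{m+1}$, up to isomorphism, form a torsor under $\Ext^0(x_k^*\mathbb L_X, k)$ \cite[theorem 1.5]{Ol}. This vector space is a representation of $G_k$, so $\gamma_m$ acts on the torsor by a translation. The translation is killed by $e$, hence trivial. Thus $\gamma_m$ lifts to $G(V/t^{m+1})$. The kernel of reduction is a $k$-vector space, so the lift may be chosen of order dividing $e$. The claim follows by completeness.

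Let $G' \subseteq G$ be the closure of the generic fiber, and $E \subseteq G'$ the closure of the generic identity. Then $G'/E$ is a flat separated group of finite type with affine generic fiber, so it is affine \cite[2.3.1 and 4.B]{An}. As $E_k$ is finite, $G'_k$ is affine. But $G'_k$ contains all the elements $\gamma$ above, and their images are dense in the maximal abelian variety quotient of $G_{\mathrm{ant}}$. That quotient is therefore trivial, and $G_k$ is affine.
\end{proof}

The next lemma adapts the use of symmetric powers of an atlas in \cite[chapter 6]{LMB}.

\begin{lemma}\label{lemma atlas}
Every Noetherian stack $X$ has a Nisnevich cover $X'$ which admits a smooth surjection with geometrically connected fibers from a Noetherian algebraic space.
\end{lemma}
\begin{proof}
For a smooth representable $U \to X$ of finite presentation, the connected components of the fibers form an \'etale representable stack $\pi_0(U/X)$ over $X$. The map $U \to \pi_0(U/X)$ is smooth and surjective with geometrically connected fibers \cite[2.5.2]{Ro}.

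Take for $U$ a smooth affine cover, and stratify $X$ so that $\pi_0(U/X)$ is finite of constant degree over each stratum. For each degree $d$ which occurs, let $\mathrm{Conf}_d \subseteq \mathbb A^d_\ZZ$ be the complement of the diagonals and put
\[
U^{(d)} = (U \times_X \dots \times_X U \times \mathrm{Conf}_d)/\Sigma_d.
\]
The action is free, so this is an algebraic space, smooth over $X$. Over a stratum of degree $d$, the tuples meeting every component exactly once sweep out one connected component of each geometric fiber of $U^{(d)}$. This gives a section of $\pi_0(U^{(d)}/X)$ over the stratum. We take $X' = \coprod_d \pi_0(U^{(d)}/X)$.
\end{proof}

The following is a variant of the extension theorem for homomorphisms in \cite[I.2.7]{FC}.

\begin{lemma}\label{lemma extension}
Let $S$ be a normal integral Noetherian algebraic space with generic point $\zeta$. Let $Y \to S$ be a smooth algebraic space of finite presentation with geometrically connected fibers and a section $e$. Let $\Jcal \to S$ be semi-abelian, with $\Jcal_\zeta$ abelian. Then every rational map $\phi\colon Y_\zeta \dashrightarrow \Jcal_\zeta$ sending $e(\zeta)$ to $0$ extends to an $S$-morphism $Y \to \Jcal$.
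\end{lemma}
\begin{proof}
Extensions are unique, so we may assume that $S$ is affine. By Weil's theorem \cite[4.4/1]{BLR}, $\phi$ is defined on all of $Y_\zeta$. If $S$ is the spectrum of a discrete valuation ring, $\phi$ extends to a map into the N\'eron model. By connectedness it lands in the identity component, which is $\Jcal$ \cite[7.4/3]{BLR}.

In general, choose a blow-up $S' \to S$ over which the closure $\Gamma$ of the graph of $\phi$ is flat \cite[I.5.7]{RG}. Each point of $S'$ is the center of a discrete valuation of the function field. Over its valuation ring, $\Gamma$ is the closure of its generic fiber, hence a graph. So $\Gamma \to Y_{S'}$ is an isomorphism on all fibers, and thus an isomorphism. We obtain $\phi'\colon Y_{S'} \to \Jcal$.

Let $s$ be a geometric point of $S$ and put $F = (S'_s)_{\mathrm{red}}$, which is proper and connected. The points $y \in Y_s$ for which $\phi'(F \times y)$ lies in a fixed affine neighborhood of $0$ form an open set. It contains $e(s)$, so it is dense. For these $y$ the map $\phi'$ is constant on $F \times y$, and by separatedness the same holds for all $y$. Thus $\phi'$ contracts the fibers of the proper map $\pi\colon Y_{S'} \to Y$. Since $\pi_*\Ocal = \Ocal_Y$, it factors through $Y$.
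\end{proof}

\subsection{Construction of the cover}

\begin{proof}[Proof of theorem \ref{theorem cover}]
We use corollary \ref{cor covers} freely, and may assume that $X$ is integral. Choose a finite extension $k$ of the generic residue field over which the generic gerbe has a point, with stabilizer $G$. Every abelian variety over $\bar k$ is an isogeny factor of a Jacobian. So by Chevalley's theorem we may enlarge $k$ until $G' = G^0_{\mathrm{red}}$ is a smooth subgroup with a homomorphism
\[
\rho\colon G' \to \Pic^0(C)
\]
having affine kernel, where $C$ is a smooth projective curve of genus $g \geq 2$.

Choose a finite surjection from a scheme $M$ to the stack of stable curves of genus $g$ over $\ZZ$ \cite[16.6]{LMB}. Enlarge $k$ so that $C$ comes from $M(k)$. The stack $\B G'$ is finite over the generic gerbe of $X$. Replace $X$ by the normalization in $\B G'$ of the closure of the image of $\B G' \to X \times M$. By excellence this is a proper representable cover.

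Now $X$ is normal, has generic gerbe $\B G'$, and carries a stable curve extending $C$. The identity component $\Jcal$ of its Picard space is semi-abelian \cite[9.4/1]{BLR}. Let $\overline\Jcal$ parametrize the torsion-free sheaves of rank one and Euler characteristic $1$ which are stable for the canonical polarization. Stability means that $\chi(F_D) > \deg_D(\omega)/(2g-2)$ for each proper subcurve $D$. The right side is never an integer, so stability agrees with semistability. Hence $\overline\Jcal \to X$ is proper and representable \cite[theorem A]{Es}. Tensor product defines an action of $\Jcal$ on $\overline\Jcal$, and the generic fiber of $\overline\Jcal$ is $\Pic^g(C)$.

The map $\rho$ defines a $\Jcal$-torsor $\Tcal$ over a dense open substack of $X$. For every $N \geq 1$, the generic fiber of $(N\Tcal) \times^{\Jcal} \overline\Jcal$ is $[\Pic^g(C)/G']$, with $G'$ acting through $N\rho$. It therefore has affine stabilizers. This persists under representable \'etale base change. So, applying lemma \ref{lemma atlas} and passing to connected components, we may also assume that $X$ has a smooth atlas $U$ with geometrically connected fibers. All fiber powers of $U$ over $X$ are then normal and integral.

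Torsors under an abelian variety over a field have finite order. After replacing $\Tcal$ by a multiple, we may thus trivialize it over a dense open $U^\circ \subseteq U$. Its descent datum is a cocycle $U^\circ \times_X U^\circ \to \Jcal$ vanishing on the diagonal. By lemma \ref{lemma extension}, applied to $U \times_X U \to U$, this extends to $U \times_X U$. The extension is a cocycle by density. Hence $\Tcal$ extends from a dense open substack to a $\Jcal$-torsor on all of $X$.

The stack $\Tcal \times^{\Jcal} \overline\Jcal$ is proper and representable over $X$. The reduced closure of any point of its generic fiber surjects onto $X$, and has affine stabilizers by lemma \ref{lemma specialization}.
\end{proof}

\section{Formal neighborhoods of strata}\label{section formal}

Throughout this section $Z$ is an integral closed substack of a stack $X$, and we are in one of two cases:
\begin{itemize}
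\item characteristic zero: $X$ has finite type over $\QQ$;
\item characteristic $p$: $X$ is well stabilized of finite type over $\ZZ_{(p)}$, and $Z \subseteq X_{\FF_p}$.
\end{itemize}
Let $I$ be the ideal of $Z$, let $X_n$ be cut out by $I^{n+1}$, and write $\gr^n$ for $I^n/I^{n+1}$ and its pullbacks. \emph{Shrinking} $X$ means passing to an open substack which meets $Z$. We build quotient charts for the $X_n$ in \ref{subsection charts}. We use them to prove excision in \ref{subsection excision} and to construct compact objects in \ref{subsection compact}.

\subsection{Quotient charts}\label{subsection charts}

After a finite field extension, the generic stabilizer $G$ of $Z$ contains a split smooth connected solvable subgroup $L = T \ltimes N$ with $G/L$ proper: take a Borel subgroup of the affine part of $G^0_{\mathrm{red}}$. Here $T$ is a split torus and $N$ is unipotent. In characteristic $p$ we have $N=1$.

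Algebraic groups and finite field extensions are local complete intersections. So after shrinking $X$ these data spread out. We get an affine scheme $S$, a group $L = T \ltimes N$ over $S$, and a proper representable surjection $\B L \to Z$, such that $S \to Z$ is syntomic. In characteristic zero we may assume that $S \to Z$ is smooth and that $\operatorname{Lie}(N) = \Lambda \otimes \Ocal_S$ for a representation $\Lambda$ of $T$ over $\QQ$.

We want to deform this cover, as in \cite{AHR}. Since $L$ need not be linearly reductive there are obstructions, which we remove by enlarging the group. In characteristic $p$, put $H_c = T$ for all $c$. In characteristic zero, put $H_c = T \ltimes N_c$, where $\operatorname{Lie}(N_c)$ is the free nilpotent Lie algebra of class $c$ on $\Lambda$. For large $c$ there is a surjection $S \times H_c \to L$, and hence a flat surjection $Y_0 = S \times \B H_c \to Z$.

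\begin{lemma}\label{lemma charts}
For each $n \geq 1$ and all large $c$ there exist:
\begin{enumerate}[\normalfont\indent(1)]
\item a flat representable map $Y_n \to X_n \times \B H_c$ extending $Y_0 \to Z \times \B H_c$;
\item a vector bundle $\Vcal$ on $Y_{n-1} = Y_n \times_{X_n} X_{n-1}$, and a map $\sigma\colon \Vcal \to I\Ocal_{Y_n}$ inducing an isomorphism $\Vcal|_{Y_0} \cong \gr^1$.
\end{enumerate}
The stack $Y_n$ is affine over $\B H_c$. In characteristic $p$, the $Y_n$ may be chosen compatibly for all $n$.
\end{lemma}
\begin{proof}
We first show that every class in $H^2(Y_0, F)$, with $F$ a quasi-coherent sheaf, dies after increasing $c$. In characteristic $p$ the group is zero. In characteristic zero, the class comes from a finite dimensional $\QQ$-subrepresentation of $\Gamma(S,F)$, so it is given by an extension of $H_c$ by a vector group. This extension has the form $T \ltimes N'$ with $N'$ unipotent. A $T$-equivariant lift of $\Lambda$ to $\operatorname{Lie}(N')$ splits it over $H_{c'}$, once $c'$ is at least the class of $N'$.

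The map $Y_0 \to Z \times \B H_c$ pulls back along $Z \to Z \times \B H_c$ to $S \to Z$. So its cotangent complex $\mathbb L$ is perfect of Tor-amplitude in $[0,1]$, and is a vector bundle in characteristic zero. The obstruction to extending $Y_n$ to $Y_{n+1}$ lies in $\Ext^2(\mathbb L, \gr^{n+1})$ \cite[theorem 1.4]{Ol}. In characteristic $p$ this group vanishes. In characteristic zero it equals $H^2(Y_0, \mathbb L^\vee \otimes \gr^{n+1})$, and the obstruction is compatible with the flat base change $\B H_{c'} \to \B H_c$. So it dies for large $c'$. This proves (1). The $H_c$-torsor over $Y_n$ is a nilpotent thickening of $S$, hence affine.

For (2), start with $\Vcal = \gr^1$ when $n=1$. Extensions of $(\Vcal, \sigma)$ to the next order exist locally. Any two are locally isomorphic, because the multiplication $\mu\colon \gr^1 \otimes \gr^n \to \gr^{n+1}$ is surjective. So they form a gerbe banded by $(\gr^1)^\vee \otimes \ker \mu$. Its class dies after increasing $c$.
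\end{proof}

\subsection{Excision}\label{subsection excision}

\begin{proposition}\label{prop excision}
In characteristic $p$, assume that $X$ is tamely separated and has affine stabilizers. After shrinking $X$, there is a flat concentrated morphism $f\colon W \to X$ which is an isomorphism over $Z$, such that $W$ has bounded products.
\end{proposition}
\begin{proof}
\emph{Construction of $W$.} Since the stabilizers are affine, the maps $Y_n \to X_n$ of lemma \ref{lemma charts} are finite and flat. Let $Y_n^\bullet$ be their \v Cech nerves, so that $Y_n^j = [\Spec(A_n^j)/T^{j+1}]$.

We apply \cite[theorem 1.10 and section 1.7]{AHR}, which uses Tannaka duality \cite{HR3}. Each sequence $(Y_n^j)_n$ has a unique completion $\widehat Y^j$. This is a Noetherian, cohomologically affine stack, coherently complete along $Y_0^j$. Since $Y_0^j$ is excellent, maps from $\widehat Y^j$ to a Noetherian stack with affine stabilizers are the same as compatible systems of maps from the $Y_n^j$. Algebraizing the torsors gives
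\[
\widehat Y^j = [\Spec(A^j)/T^{j+1}], \qquad A^j = \bigoplus_\chi \lim_n (A_n^j)_\chi.
\]
Compatible finite flat covers of the $Y_n$ algebraize over $\widehat Y^0$, and the results are coherently complete. By uniqueness, the projections $\widehat Y^j \to \widehat Y^0$ are therefore finite flat, and $\widehat Y^\bullet$ is a groupoid. Thus $\Spec(A^\bullet)$ is a flat finitely presented groupoid of Noetherian affine schemes. Let $W$ be its quotient.

Then $W$ has affine diagonal, and $\widehat Y^0 \to W$ is a finite flat surjection with \v Cech nerve $\widehat Y^\bullet$. So $W$ has bounded products by corollaries \ref{cor covers} and \ref{cor ascent}. The maps $\widehat Y^j \to X$ descend to $f\colon W \to X$. All closed points of $\widehat Y^0$ lie in $Y_0$, so by Nakayama's lemma $I$ generates the ideal of $Y_0$. Hence $f$ is an isomorphism over every $X_n$. It is flat by the local criterion at the closed points.

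\emph{The relative stabilizers.} The relative inertia of $f$ has finite type over $W$ and is trivial over $Z$. The restriction of its sheaf of differentials to the identity section is coherent and vanishes at all closed points, so it is zero. Thus the relative stabilizers are finite \'etale. By (B), it remains to show that at a point $w$ of characteristic $p$ they contain no element $\kappa$ of order $p$. We will extend such a $\kappa$ over a valuation ring.

Choose a valuation ring $V$ with algebraically closed fraction field $K$ and value group $\QQ$, and a point $b \in \Spec(A^0)(V)$ with generic point over $w$ and closed point over $Z$. Let
\[
\Delta \subseteq T(K)/T(V) = \QQ^{\dim T}
\]
be the set of $v$ for which $v \cdot b_K$ extends to a $V$-point with closed point over $Z$. It contains $0$. For $\gamma \in \Aut_W(b_K) \subseteq \Spec(A^1)(K)$, let $\Gamma_\gamma \subseteq \Delta \times \Delta$ be the set of $(v,v')$ for which $(v,v')\cdot \gamma$ extends to a $V$-point. Both sets are defined by linear inequalities, one for each homogeneous function, so they are convex.

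The projections $\widehat Y^1 \to \widehat Y^0$ are finite. By the valuative criterion, $\Gamma_\gamma$ is therefore the graph of a bijection of $\Delta$. These bijections form an action of $\Aut_W(b_K)$, and they preserve averages because their graphs are convex. So $\kappa$ fixes the average $v$ of any of its orbits. This means that $\kappa$ extends to an automorphism $\kappa_V$ of $v\cdot b \in W(V)$, necessarily with $\kappa_V^p=1$.

Now $f(\kappa_V)$ is generically trivial, hence trivial by tame separatedness. For a nonzero nonunit $t$, each $\Spec(V/t^m)$ lands in some $X_n$, over which $f$ is an isomorphism. So $\kappa_V$ is trivial modulo every $t^m$. As $W$ has affine diagonal, $\kappa_V=1$, a contradiction.
\end{proof}

\subsection{Compact objects}\label{subsection compact}

\begin{proposition}\label{prop compact}
In either characteristic, after shrinking $X$, the category $\QCoh_Z(X)$ is compactly generated.
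\end{proposition}
\begin{proof}
Let $\Spec(R) \to X$ be a smooth affine cover and $u$ a generic point of the preimage of $Z$. Then $I$ generates the maximal ideal of $R_u$. Choose minimal generators $x_1, \dots, x_r$, with Koszul complex $K(x)$. For large $n>r$, the subcomplex $F^{n+1}$ with terms $I^{n+1-j}K(x)_j$ is acyclic \cite[IV.A.3]{Se}. On some neighborhood of $u$, this acyclicity persists, and the $x_i$ generate $I$ and form a basis of $I/I^2$. Shrink $X$ into the image of this neighborhood, and apply lemma \ref{lemma charts} for this $n$.

Let $f\colon Y_n \to X$ be the resulting map. It is concentrated, since $Y_n$ is representable over $X \times \B H_c$. Contraction with $\sigma$ defines a bounded coherent complex $K$ on $Y_n$, with
\[
K_0 = \Ocal_{Y_n}, \qquad K_j = \textstyle\bigwedge^j \Vcal|_{Y_{n-j}} \quad (1 \leq j \leq r).
\]
Let $\Spec(D)$ be a smooth affine chart of $Y_n \times_X \Spec(R)$, so that $D$ is flat over $R/I^{n+1}$. Lifts of the $x_i$ along $\sigma$ form a basis of $\Vcal$ on this chart. They identify $K$ with $(K(x)/F^{n+1}) \otimes_{R/I^{n+1}} D$. Hence for every complex of $R$-modules $M$ we have
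\begin{equation}\label{equation koszul}
H_*(K|_D \otimes_R^{\mathrm L} M) = H_*(K(x) \otimes_R M) \otimes_{R/I^{n+1}} D.
\end{equation}

For each character $\chi$ of $T$, put $P_\chi = f_*(K(\chi))$. This is supported on $Z$, and we claim that it is perfect. First, $f_*$ preserves bounded coherent complexes. By d\'evissage it suffices to see this for $Y_0 \to \B L \to Z$. The second map is proper and representable. The first is an isomorphism in characteristic $p$. In characteristic zero it is a unipotent gerbe, whose pushforward is computed by the finite complex of Lie algebra cochains. Second, the projection formula and \eqref{equation koszul} show that $P_\chi|_R \otimes^{\mathrm L}_R M$ is $r$-truncated for every discrete $M$. This proves the claim.

By the projection formula,
\[
\hom(P_\chi^\vee, F) = \Gamma(Y_n, K(\chi) \otimes f^*F).
\]
Since $Y_n$ has finite cohomological dimension, $P_\chi^\vee$ is compact. The characters of $T$ generate $\QCoh(\B H_c)$ \cite[theorem A]{HR1}, and hence $\QCoh(Y_n)$. So if $F$ is right orthogonal to all $P_\chi^\vee$, then $K \otimes f^*F = 0$. By \eqref{equation koszul} and faithful flatness of $Y_n \to X_n$, we get $K(x) \otimes F|_R = 0$. If $F$ is supported on $Z$, this forces $F=0$.
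\end{proof}

\section{Proofs of the main results}

We first work at a single prime, and then assemble the primes.

\subsection{One prime at a time}

\begin{theorem}\label{theorem local}
\begin{enumerate}[\normalfont(1)]
\item If $X$ is a stack over $\QQ$, then $X$ has bounded products and $\QCoh(X)$ is compactly generated.
\item If $X$ is a well stabilized, tamely separated stack over $\ZZ_{(p)}$, then $X$ has bounded products and $\QCoh_{X_{\FF_p}}(X)$ is compactly generated.
\end{enumerate}
\end{theorem}
\begin{proof}
The conclusions pass to stacks which are affine over $X$. For products this is corollary \ref{cor ascent}. For compact generation it holds because affine pushforward is conservative and preserves colimits. So by (A) and proposition \ref{prop approximation} we may assume that $X$ has finite type.

To bound products, we may assume by theorem \ref{theorem cover} that $X$ has affine stabilizers. Case (1) then follows from (B). In case (2), let $V$ be maximal among the open substacks which contain $X_\QQ$ and have bounded products. Suppose that $V \neq X$, and let $Z$ be a reduced irreducible component of the complement. Choose an open substack $X'$ meeting $Z$, with $X' \setminus Z \subseteq V$, over which proposition \ref{prop excision} applies. By propositions \ref{prop examples}(2) and \ref{prop descent}, $X'$ has bounded products. Then so does $V \cup X'$ by corollary \ref{cor covers}, contradicting maximality.

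Return to an arbitrary $X$ of finite type as in the statement. We now know that $\QCoh(X)$ is dualizable, and hence so is each retract $\QCoh_Z(X)$. We show by Noetherian induction that $\QCoh_Z(X)$ is compactly generated, for all closed $Z$ in case (1) and all closed $Z \subseteq X_{\FF_p}$ in case (2). Let $Z$ be nonempty. By proposition \ref{prop compact}, applied away from all components of $Z$ but one, there is an open $X'$ meeting $Z$ with $\QCoh_{Z \cap X'}(X')$ compactly generated. Now apply (D) to
\[
\QCoh_{Z \setminus X'}(X) \to \QCoh_Z(X) \to \QCoh_{Z \cap X'}(X'). \qedhere
\]
\end{proof}

\subsection{All primes at once}

By (A) and theorem \ref{theorem cover}, every stack $X$ has a finitely presented descent cover $X' \to X$ with affine stabilizers.

\begin{lemma}\label{lemma assemble}
Let $X' \to X$ be such a cover. Suppose that $X$ is well stabilized and tamely separated, and that some $X'[1/N]$ has finite cohomological dimension. Then $X$ has bounded products.
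\end{lemma}
\begin{proof}
The stacks $X'[1/N]$ and $X'_{(p)}$ have bounded products, by corollary \ref{cor ascent} and theorem \ref{theorem local}. We may take $N$ squarefree. If $N = pN'$, then $X'_{(p)} \to X'[1/N']$ is flat, affine, and an isomorphism modulo $p$. So $X'[1/N']$ has bounded products by propositions \ref{prop examples}(2) and \ref{prop descent}. By induction so does $X'$, and hence $X$.
\end{proof}

\begin{proof}[Proof of theorem \ref{theorem main}]
Theorem \ref{theorem criterion} gives the equivalence of (1) and (2), and the statement about $1$-affineness. By lemma \ref{lemma heart} we may now assume that $X$ is classical. Then (3) implies (1), and (4) implies (2) by lemma \ref{lemma assemble}.

Assume (1) and (2). By proposition \ref{prop necessity}, $X$ is well stabilized and tamely separated. Decomposing torsion objects into their $p$-primary parts gives a short exact sequence
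\[
\prod_p \QCoh_{X_{\FF_p}}(X_{(p)}) \to \QCoh(X) \to \QCoh(X_\QQ).
\]
The outer terms are compactly generated by theorem \ref{theorem local}, so (D) gives (3).

It remains to show that $X$ is eventually concentrated. Let $Y \to X$ be representable, where $Y$ has affine stabilizers. By corollary \ref{cor ascent}, the previous paragraph applies to $Y$. By (B), $\Ocal_{Y_\QQ}$ is compact. By the Thomason--Neeman localization theorem it is therefore a retract of $P_\QQ$, for some compact object $P$ of $\QCoh(Y)$. Compact objects are perfect, and maps between perfect complexes commute with rationalization. Clearing denominators, we find maps $\Ocal_Y \to P \to \Ocal_Y$ whose composite is an integer $N \geq 1$. So the structure sheaf of $Y[1/N]$ is compact, which means that $Y[1/N]$ has finite cohomological dimension \cite[remark 4.6]{HR2}.
\end{proof}

\begin{proof}[Proof of corollary \ref{corollary main}]
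Necessity is part of theorem \ref{theorem main}. For sufficiency we check the last hypothesis of lemma \ref{lemma assemble}. If there are finitely many residue characteristics, some $X'[1/N]$ lies over $\QQ$, and (B) applies.

If $X$ has finitely presented inertia, then so does $X'$. Apply lemma \ref{lemma constructible} to the inertia of $X'$ over an affine cover, obtaining an integer $N$. Let $G$ be a geometric stabilizer of $X'$ in characteristic $p \nmid N$. It is affine and contains no $\GG_a$, so it contains a torus $T$ with $G/T$ finite of degree prime to $p$. The degree of $G^0/T$ is a power of $p$, so $G^0=T$ and $G$ is nice. Thus (B) applies to $X'[1/N]$.
\end{proof}

\end{document}
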